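\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.8in]{geometry}
\numberwithin{equation}{section}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dt}{\partial_t}
\newcommand{\nab}{\nabla}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sfa}{\mathsf{a}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfg}{\mathsf{g}}
\DeclareMathOperator{\diverge}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{remark}[lem]{Remark}
\newtheorem{thmintro}{Theorem}

\title{Ginzburg-Landau spiral dynamics driven by self-generated currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

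\begin{document}
\maketitle

\begin{abstract}
We consider the complex Ginzburg-Landau equation $\dt u=\Delta u+(1+iq)\ep^{-2}u(1-|u|^2)$ on a bounded planar domain. For $q>0$ the energy is neither dissipated nor conserved, and the vortices are the centers of rotating spiral waves. We treat the waves as an applied current acting on the cores. By estimating the coupling between this current and the core velocities at every length scale, we show that a well-prepared configuration of spirals persists as long as its centers stay away from each other and from the boundary. We then derive the frequency of the pattern and the law of motion of the centers as $\ep\to0$, throughout the range $|\log\ep|\le \pi/(2q)+O(1)$. This proves, for this equation, the near-field and far-field laws obtained formally by Aguareles, Chapman and Witelski.
\end{abstract}

\section{Introduction}

\subsection{Formulation of the equation}

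Let $\Omega\subset\R^2$ be smooth, bounded and simply connected. The complex Ginzburg-Landau equation with core size $\ep>0$ and twist $q$ is
\begin{equation}\label{cgl}
\begin{cases}
\dt u=\Delta u+\dfrac{1+iq}{\ep^2}\,u(1-|u|^2)&\text{in }\Omega\times\R^+,\\
\partial_\nu u=0&\text{on }\partial\Omega\times\R^+.
\end{cases}
\end{equation}
It is the amplitude equation of a reaction-diffusion system with equal diffusivities near a Hopf bifurcation, and a basic model of pattern formation \cite{AK}. The modulus and argument of $u\in\mathbb C$ are the amplitude and phase of the local oscillation, and $q$ measures the dependence of the frequency on the amplitude. By conjugation we may assume $q>0$. The maximum principle bounds $|u|$, so solutions are global.

For $q=0$ a zero of degree one is modeled on the vortex $U_0=\rho_0(r)e^{i\theta}$, where $\rho_0$ is the unique positive profile with $\rho_0(0)=0$, $\rho_0(\infty)=1$ and $\Delta U_0+U_0(1-|U_0|^2)=0$; see \cite{PR}. For $q>0$ the zero also emits a radial current, which bends the level lines of the phase into spirals. This current grows with the logarithm of the distance to the core and saturates at the screening length $\ep e^{\pi/(2q)}$. To compare this length with the size of $\Omega$ we let $q=q(\ep)$ and put
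\[
L=|\log\ep|,\qquad \mu_\ep=\frac{\pi}{2q}-L-c_*,\qquad c_*=\lim_{R\to\infty}\Big(\int_0^R\rho_0^2(1-\rho_0^2)\,r\,dr-\log R\Big).
\]
We distinguish two regimes as $\ep\to0$:
\begin{equation}\label{regimes}
\begin{array}{ll}
\text{Regime 1 (near field):}&\mu_\ep\to+\infty\ \text{ and }\ qL\to\kappa\in[0,\pi/2],\\
\text{Regime 2 (far field):}&\mu_\ep\to\mu\in\R,\ \text{ so that }\ qL\to\kappa=\pi/2.
\end{array}
\end{equation}
Up to subsequences, they exhaust the cases in which $\Omega$ is a bounded number of screening lengths across.

\subsection{Definitions and notation}

We identify $\R^2$ with $\mathbb C$, and write $X^\perp=iX$, $(v,w)=\re(v\bar w)$ and $\langle v,w\rangle=\int(v,w)\,dx$. The Neumann heat semigroup of $\Omega$ is $e^{t\Delta}$. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ hide constants independent of $\ep$, and $o(1)$ tends to zero with $\ep$ \emph{uniformly in space and time}.

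Fix $n\ge1$ and degrees $d_1,\dots,d_n\in\{\pm1\}$. Let $\cC$ be the set of configurations $a=(a_1,\dots,a_n)$ of distinct points of $\Omega$. We use the Green's functions defined by
\begin{gather*}
-\Delta_xG^D=2\pi\delta_{x'},\quad G^D|_{\partial\Omega}=0;\qquad (-\Delta_x+\lambda)G^\lambda=2\pi\delta_{x'},\quad\partial_\nu G^\lambda=0\quad(\lambda>0);\\
-\Delta_xG^N=2\pi(\delta_{x'}-|\Omega|^{-1}),\quad \partial_\nu G^N=0,\quad \textstyle\int_\Omega G^N\,dx=0.
\end{gather*}
Their regular parts are $S^\bullet(x,x')=G^\bullet(x,x')+\log|x-x'|$. Two renormalized energies will appear:
\[
W^D=\pi\sum_{j\ne l}d_jd_lG^D(a_j,a_l)+\pi\sum_jS^D(a_j,a_j),\qquad
W^N=\pi\sum_{j\ne l}G^N(a_j,a_l)+\pi\sum_jS^N(a_j,a_j).
\]
Let $\theta_j=\arg(x-a_j)$, and let $\Theta_a$ be the sum of $\sum_j d_j\theta_j$ and the harmonic function of mean zero for which $\partial_\nu\Theta_a=0$. Then $\nab\Theta_a=-\sum_j d_j\nab^\perp G^D(\cdot,a_j)$.

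In Regime 2 there are a unique $\lambda=\lambda(a)>0$ and a unique unit vector $\beta=\beta(a)$ with positive entries such that
\begin{equation}\label{eig}
\beta_jS^\lambda(a_j,a_j)+\sum_{l\ne j}\beta_lG^\lambda(a_j,a_l)=\mu\beta_j,\qquad j=1,\dots,n;
\end{equation}
see Lemma \ref{eigen}. We set
\[
h_a=\sum_l\beta_lG^\lambda(\cdot,a_l)>0,\qquad \hat h_j=\frac{h_a}{\beta_j}+\log|x-a_j|-\mu .
\]
The function $\hat h_j$ is $C^1$ near $a_j$, and \eqref{eig} says that $\hat h_j(a_j)=0$. The \emph{outer phase} $\chi_a$ and the \emph{frequency} $\omega=\omega(a)$ are
\begin{equation}\label{outer}
\begin{array}{lll}
\chi_a=\Theta_a+\tan(qL)\sum_lG^N(\cdot,a_l),\quad&\omega=2\pi n\tan(qL)/|\Omega|\quad&\text{in Regime 1},\\[2pt]
\chi_a=\Theta_a+q^{-1}\log h_a,&\omega=\lambda(a)/q&\text{in Regime 2}.
\end{array}
\end{equation}

\subsection{Known results and predictions}

When $q=0$ the vortices follow the gradient flow of the renormalized energy on the time scale $L$, as proved by Lin \cite{Lin} and Jerrard and Soner \cite{JS}. A complex coefficient in front of $\dt u$ was treated in \cite{KMMS,Miot}. Those equations still dissipate the energy and do not produce spirals. Prescribed applied currents, which destroy the dissipation, were treated by Tice \cite{Tice} and by Serfaty and Tice \cite{ST}.

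For $q\neq0$ the rigorous theory has centered on a single rigidly rotating spiral. It was constructed by Greenberg \cite{Gr} and by Kopell and Howard \cite{KH}. Hagan \cite{Ha} computed its exponentially small wavenumber formally, and his formula was proved by Aguareles, Baldom\'a and M-Seara \cite{ABS}.

The interaction of spirals has been studied by formal asymptotics for more than thirty years; see \cite{PN} and the review \cite{AK}. Aguareles, Chapman and Witelski obtained laws of motion for small $q$ by matched expansions, in the plane \cite{ACW1} and in bounded domains \cite{ACW2}. They predict that the direction of the interaction turns by a right angle as $qL$ increases from $0$ to $\pi/2$. At the screening length they predict a motion governed, through the Cole-Hopf transformation, by an eigenvalue problem of the form \eqref{eig}. We know of no rigorous derivation of these laws for any $\kappa>0$. The energy methods of the preceding paragraphs do not apply directly. The energy of a spiral exceeds that of a vortex by an amount of order at least $L$, and the twist exchanges energy with the solution at all scales between $\ep$ and $1$.

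\subsection{Summary of main results}

Write $r=\ep+\min_j|x-a_j|$. In Section \ref{sec-ref} we glue $n$ exact spirals to the outer phase $\chi_a$, obtaining a smooth function $U_a$ with a zero of degree $d_j$ at $a_j$. We also define a weight $Y=Y(r)\ge1$, which equals $1/\cos(q\log(r/\ep))$ near the centers and a constant $Y_*$ away from them. The current of a spiral has size $Y/r$. If $\kappa<\pi/2$, then $Y\asymp1$.

We call the initial data \emph{well-prepared} at $a^0\in\cC$ if $u(0)=e^{if_0}(U_{a^0}+z_0)$, where $f_0$ is real, $f_0$ and $z_0$ are smooth with zero normal derivative, $z_0(a_j^0)=0$ for all $j$, and for some constant $C_0$
\begin{equation}\label{wp}
|\nab^kf_0|\le C_0\ep^{1-k}\quad(1\le k\le3),\qquad |\nab^kz_0|\le o(1)\,\ep^{2-k}r^{-5/4}\quad(0\le k\le3).
\end{equation}
The perturbation of the phase need not be small. From now on $u$ solves \eqref{cgl} with such data, in one of the regimes \eqref{regimes}. For a curve $a(t)$ we write
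\[
[a]=\sup_{0<|t-t'|\le1}\frac{|a(t)-a(t')|}{|t-t'|^{7/8}},\qquad \bar\omega(t)=\int_0^t\omega(a(t'))\,dt'.
\]

The first result says that no spirals are created or destroyed while the centers remain separated, however long that is.

\begin{thmintro}[proved in Section \ref{sec-control}]\label{T1}
Let $\cA\subset\cC$ be a compact neighborhood of $a^0$. For small $\ep$ there is a $C^1$ curve $a(t)$ with $a(0)=a^0$, defined up to the first time $t_\ep\in(0,\infty]$ at which it meets $\partial\cA$, with the following properties. The zeros of $u(t)$ are exactly the points $a_j(t)$, and they have degrees $d_j$. Moreover $u=e^{i(\bar\omega+f)}(U_{a(t)}+z)$ with $f$ real, and on $\Omega\times[0,t_\ep)$
\begin{equation}\label{main-est}
[a]=o(1),\qquad|\nab f-\nab e^{t\Delta}f_0|\le o(1)\,Yr^{-1/4},\qquad |z|+\ep|\nab z|\le o(1)\,\ep^{3/4}(\ep/r)^{9/8}.
\end{equation}
\end{thmintro}

In the original time scale the centers are frozen, and the pattern selects its frequency.

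\begin{thmintro}[proved in Section \ref{sec-original}]\label{T2}
On every fixed interval $[0,T]$ we have $a(t)=a^0+o(1)$ and $f=e^{t\Delta}f_0+o(Y_*)$. Furthermore, whenever $t+1<t_\ep$,
\[
\|f(t+1)-f(t)\|_{L^\infty}\le Ce^{-ct}+o(Y_*).
\]
\end{thmintro}

If $\kappa>0$, then $\omega\asymp Y_*$. In that case the medium oscillates, after a transient and to leading order, with the frequency \eqref{outer}. Our main result describes the motion on the time scale $L$.

\begin{thmintro}[proved in Section \ref{sec-accelerated}]\label{T3}
Let $a^*:[0,T]\to\cC$ satisfy $a^*(0)=a^0$ and the following law.
\begin{enumerate}
\item In Regime 1,
\begin{equation}\label{law1}
\dot a_j^*=-\frac{\kappa\cot\kappa}{\pi}\,\nab_{a_j}W^D(a^*)-\frac{\kappa d_j}{\pi}\,\nab^\perp_{a_j}W^N(a^*),
\end{equation}
where $\kappa\cot\kappa=1$ if $\kappa=0$.
\item In Regime 2, with $\lambda=\lambda(a^*)$ and $\beta=\beta(a^*)$,
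\begin{equation}\label{law2}
\dot a^*_j=-\pi d_j\Big(\nab_x^\perp S^\lambda(a^*_j,a^*_j)+\sum_{l\ne j}\frac{\beta_l}{\beta_j}\nab_x^\perp G^\lambda(a^*_j,a^*_l)\Big).
\end{equation}
\end{enumerate}
Take $\cA$ to be a compact neighborhood of $a^*([0,T])$. Then $t_\ep>LT$ for small $\ep$, and $a(Ls)\to a^*(s)$ uniformly for $s\in[0,T]$.
\end{thmintro}

\begin{remark}\mbox{}
\begin{enumerate}
\item The law \eqref{law1} is the classical gradient flow when $\kappa=0$, and is Hamiltonian when $\kappa=\pi/2$. The energy $W^N$ does not involve the degrees, because spirals of both orientations emit the same radial current.
\item Differentiating \eqref{eig} shows that $\nab_{a_j}\lambda$ is parallel to $\nab\hat h_j(a_j)$. Hence \eqref{law2} conserves $\lambda$, and a single spiral travels along a level curve of its own frequency.
\item We do not treat collisions, ill-prepared data, a complex diffusion coefficient, or the case $\mu_\ep\to-\infty$, in which the motion is expected to be exponentially slow.
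\end{enumerate}
\end{remark}

Our splitting of $u$ is adapted from Tice's treatment of an applied current \cite{Tice}. There one writes $u=ve^{if}$ and fixes a gauge in which the non-dissipative forcing becomes a term $2iZ\cdot\nab v$. The key observation is that the resulting interaction is a pairing of the current $Z$ with the vortex velocity. After integration in time this pairing is controlled by the product estimate of \cite{SS}. The logarithmically large friction makes it small, and a maximal-time argument closes. In the limit $Z$ exerts a Lorentz force.

Here the current is produced by the spirals themselves. Both \eqref{law1} and \eqref{law2} turn out to be Lorentz laws with a renormalized friction. Since the current is unknown and singular at the cores, we cannot use a global energy bound or quote the product estimate. Instead we work on parabolic cylinders of every size $\ell\in[\ep,1]$. Pairings with the velocity are estimated by the Love-Young inequality, which needs only the seminorm $[a]$. A balance of forces then bounds this seminorm at scale $\ell$, with a gain of $1/\log(\ell/\ep)$.

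Other tools are also borrowed. Weighted norms, blow-up and Liouville theorems are used as in the gluing constructions of \cite{PR,DDW}. Testing with adjoint translation modes is the usual solvability condition of the formal theory \cite{AK,ACW1}.

\subsection{Plan of the paper}

Section \ref{sec-dev} introduces the splitting and controls the deviation from $U_a$. Sections \ref{sec-original} and \ref{sec-accelerated} treat the original and the accelerated time scale. Appendix \ref{app} contains the analysis of a single spiral and of \eqref{eig}, and does not depend on those sections.

\section{Evolution of the deviation}\label{sec-dev}

\subsection{The reference configuration}\label{sec-ref}

Lemma \ref{profile} provides an absolute constant $M\ge200$ and a solution $U=\rho e^{i(\theta+\varphi)}$ of
\[
\Delta U+(1+iq)U(1-|U|^2)=0\quad\text{in }B(0,R_q),\qquad R_q=e^{\pi/(2q)-M},
\]
with $\rho$ and $\varphi$ radial. We write $p(s)=s\varphi'(s)$. Put $Y_q(s)=1/\cos(q\log s)$ for $1\le s\le R_q$ and $Y_q(s)=1$ for $s\le 1$.

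Fix $\sigma_0\in(0,1/4)$ so small that $2\sigma_0/\ep\le R_q$ for small $\ep$ and, in Regime 2, $\mu-\log(2\sigma_0)\ge1$. Define
\[
Y(s)=Y_q(\min\{s,\sigma_0\}/\ep),\qquad Y_*=Y(\sigma_0).
\]
Without an argument, $Y$ means $Y(r)$. Since $sY_q'/Y_q=q\tan(q\log s)\le1/M$, the function $Y(s)$ is nondecreasing and $s^{-1/200}Y(s)$ is nonincreasing. In particular
\begin{equation}\label{Y1}
Y\le(r/\ep)^{1/200},\qquad Y_*\lesssim Yr^{-1/200}.
\end{equation}
The definition also gives
\begin{equation}\label{Y2}
qY(s)\lesssim\frac1{|\log s|}\ \ (\ep\le s\le\sigma_0),\qquad qY_*\to0\text{ in Regime 1},\qquad qY_*\asymp1\text{ in Regime 2}.
\end{equation}

Fix a smooth radial $\zeta:\R^2\to[0,1]$, equal to $1$ on $B(0,1)$ and supported in $B(0,2)$. Fix also a smooth function $\sigma:\cC\to(0,\sigma_0]$ such that the balls $B(a_j,3\sigma(a))$ are disjoint and contained in $\Omega$. Let $\varphi^o(s)=-\tan(qL)\log s$ in Regime 1 and $\varphi^o(s)=q^{-1}\log(\mu-\log s)$ in Regime 2. Near $a_j$ define, modulo $2\pi$,
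\[
H_j^o=\chi_a-d_j\theta_j-\varphi^o(|x-a_j|).
\]
This function is smooth in Regime 1. In Regime 2 it equals
\begin{equation}\label{Ho}
H_j^o=(\Theta_a-d_j\theta_j)+\frac1q\log\beta_j+\frac1q\log\Big(1+\frac{\hat h_j}{\mu-\log|x-a_j|}\Big).
\end{equation}
Let $\Gamma(s)=\log\rho(s/\ep)+i\big(\varphi(s/\ep)-\varphi^o(s)-c_\ep\big)$, with the real constant $c_\ep$ chosen so that $\im\Gamma(\sigma_0)=0$. The reference configuration is
\[
U_a=e^{i\chi_a}\exp\sum_j\Big[\zeta\Big(\frac{x-a_j}{\sigma(a)}\Big)\Gamma(|x-a_j|)-i\zeta\Big(\frac{x-a_j}{\sqrt\ep}\Big)\big(H_j^o(x)-H^o_j(a_j)\big)\Big].
\]
It satisfies $|U_a|\le1$ and $\partial_\nu U_a=0$. We put
\[
P_a=\frac{1-|U_a|^2}{\ep^2},\qquad b=(iU_a,\nab_aU_a)\in\R^{2n},\qquad \cE=\Delta U_a+(1+iq)P_aU_a-i\omega U_a.
\]
Let $U_j(x)=U((x-a_j)/\ep)$ if $d_j=1$, and $U_j(x)=U(\overline{(x-a_j)}/\ep)$ if $d_j=-1$. A reflection of the plane preserves \eqref{cgl} and changes the signs of the degrees and of $\perp$. \emph{In arguments that concern a single center we therefore assume that $d_j=1$.}

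\begin{lem}\label{ref}
The following hold uniformly for $a$ in compact subsets of $\cC$. Here $\partial$ is any derivative in $x$ or $a$.
\begin{enumerate}
\item In $B(a_j,\sigma(a))$ we have $U_a=e^{iH_j}U_j$. The function $H_j$ is real, does not depend on $x$ in $B(a_j,\sqrt\ep)$, and satisfies $|\partial^kH_j|\lesssim Y_*r^{1-k}$ for $k=1,2$.
\item For fixed $\delta>0$, on $\{r\ge\delta\}$ we have $U_a=e^{m+i\chi}$ with $m=o(1)$ and $\chi-\chi_a=o(Y_*)$ in $C^2$.
\item $|\partial U_a|+|b|+r|\nab_ab|\lesssim Y/r$, \ $P_a\lesssim Y^2/r^2$, \ and \ $\big|\partial|U_a|^2\big|\lesssim r^{-1}(\ep/r)^{3/2}$.
\item $|\cE|\lesssim Y_*^2/r$ \ and \ $((i-q)U_a,\cE)=o(1)\,Yr^{-5/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $|\partial^kH_j^o|\lesssim Y_*|x-a_j|^{1-k}$ for $k=1,2$; in Regime 2 this follows from \eqref{Ho} and Lemma \ref{eigen}. The cutoff at radius $\sqrt\ep$ preserves these bounds, which proves item 1.

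By Lemma \ref{profile}, $\re\Gamma=O(\ep^{1/2})$ in $C^2_{loc}((0,2\sigma_0])$. By \eqref{ric} and \eqref{arctan}, in $C^1_{loc}((0,2\sigma_0])$,
\[
p(s/\ep)=-\tan(qL)+O(qY_*^2)\ \text{ in Regime 1},\qquad qp(s/\ep)\to-\frac1{\mu-\log s}\ \text{ in Regime 2}.
\]
Hence $\im\Gamma=o(Y_*)$ in $C^2_{loc}$, which gives item 2. Item 3 follows from items 1 and 2, Lemma \ref{profile} and \eqref{Y1}.

In $B(a_j,\sigma(a))$ the equation for $U$ gives
\[
\cE=e^{iH_j}\big(2i\nab H_j\cdot\nab U_j+(i\Delta H_j-i\omega-|\nab H_j|^2)U_j\big).
\]
Thus $|\cE|\lesssim Y_*^2/r$ there, and the same bound holds elsewhere by items 2 and 3. Since $qY_*\lesssim1$, the formula also gives $|((i-q)U_a,\cE)|\lesssim Y_*/r\lesssim r^{1/5}Yr^{-5/4}$. On $\{r\ge\delta\}$ we compute instead
\[
|U_a|^{-2}((i-q)U_a,\cE)=\Delta\chi+q|\nab\chi|^2-\omega+2\nab m\cdot\nab\chi-q\Delta m-q|\nab m|^2 .
\]
By item 2 this equals $\Delta\chi_a+q|\nab\chi_a|^2-\omega+o(Y_*)$. By \eqref{outer} the first three terms add up to $O(qY_*^2)$ in Regime 1 and to $O(1)$ in Regime 2. Both are $o(Y_*)$. As $\delta$ is arbitrary, item 4 follows.
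\end{proof}

\subsection{The splitting and the choice of gauge}

The points $a_j^0$ are nondegenerate zeros of $u(0)$. They continue to $C^1$ curves of zeros $a_j(t)$ for as long as they remain nondegenerate. Write
\[
u=e^{i(\bar\omega+f)}v,\qquad v=U_{a(t)}+z,
\]
so that $z(a_j(t),t)=0$. With $S=\dt f-\Delta f$, equation \eqref{cgl} becomes
\begin{equation}\label{veq}
\dt v+i(S+\omega)v=\Delta v+2i\nab f\cdot\nab v-|\nab f|^2v+\frac{1+iq}{\ep^2}v(1-|v|^2).
\end{equation}
We fix the gauge by requiring $f(0)=f_0$, $\partial_\nu f=0$, and
\begin{equation}\label{gauge}
\dt f-\Delta f=\Lambda-\dot a\cdot b,\qquad \Lambda:=\frac2{\ep^2}\big((i-q)U_a,z\big).
\end{equation}
Since $z=e^{-i(\bar\omega+f)}u-U_a$, this is a semilinear heat equation for $f$ with a globally Lipschitz nonlinearity. It can be solved for as long as $a(t)\in\cC$ exists. In this gauge both components of $z$ are damped.

\begin{lem}
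The function $z$ satisfies $\partial_\nu z=0$ and
\begin{equation}\label{zeq}
\dt z-\Delta z+\frac{2}{\ep^2}z=g:=g_0+g_1+g_2,
\end{equation}
where
\begin{align*}
g_0&=\cE+2i\nab f\cdot\nab U_a-|\nab f|^2U_a,\\
g_1&=(3+iq)P_az-\ep^2P_a\dt U_a-(U_a,\dt U_a)U_a,\\
g_2&=2i\nab f\cdot\nab z-(iS+i\omega+|\nab f|^2)z-(1+iq)\ep^{-2}\big(2(U_a,z)z+|z|^2v\big).
\end{align*}
\end{lem}

\begin{proof}
Expand \eqref{veq} about $U_a$ and note that $\dot a\cdot b=(iU_a,\dt U_a)$. Then apply the identity $(U_a,X)U_a+(iU_a,X)iU_a=|U_a|^2X$ to $X=z$ and to $X=\dt U_a$.
\end{proof}

\subsection{Precursors for estimating the current}

We use the standard bounds \cite{EI} for the Neumann heat kernel $\cG(x,x',\tau)$ of a smooth bounded domain: for $k,l\in\{0,1\}$,
\[
|\partial_\tau^l\nab_x^k\cG|\lesssim\tau^{-1-l-k/2}e^{-c|x-x'|^2/\tau}\ \ (\tau\le1),\qquad \cG\lesssim1,\ \ |\partial_\tau^l\nab_x\cG|\lesssim e^{-c\tau}\ \ (\tau\ge1).
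\]
Since $\int\nab_x\cG\,dx'=0$, they give $|\nab e^{t\Delta}f_0|\lesssim C_0e^{-ct}$. Fix $K\ge1$ such that $|\nab e^{t\Delta}f_0|\le\frac12Kr^{-1/4}$ for every $a$.

Until the end of Section \ref{sec-dev} we assume that on an interval $[0,t_*]$, which may depend on $\ep$ in any way, $a(t)\in\cA$ and
\begin{equation}\label{boot}
[a]\le1,\qquad|\nab f|\le KYr^{-1/4},\qquad|\Lambda|\le Yr^{-5/4},\qquad|z|+\ep|\nab z|\le\ep^{3/4}(\ep/r)^{9/8}.
\end{equation}
We will improve all four bounds. Constants may depend on $K$ and $\cA$, but not on $t_*$.

Let $1\le\gamma<2$ and $0\le k\le3$. Suppose that $|t-t'|\le C\tau$ and $\tau\le1$. Then $|a(t)-a(t')|\lesssim\sqrt\tau$, and the monotonicity properties of $Y$ give
\begin{equation}\label{conv}
\int_\Omega\frac{e^{-c|x-x'|^2/\tau}}{\tau}\,(Y^kr^{-\gamma})(x',t')\,dx'\lesssim\frac{Y(\sqrt\tau+r)^k}{(\sqrt\tau+r)^\gamma}\le Y^kr^{-\gamma},\qquad r=r(x,t).
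\end{equation}

The speed $|\dot a|$ will not be known to be bounded. The next lemma controls its pairing with a field.

\begin{lem}\label{young}
Let $I\subset[0,t_*]$ be an interval of length at most $\ell^2\le1$. Suppose that $|X|\le N$ and $|X(t)-X(t')|\le N(|t-t'|/\ell^2)^{1/4}$ on $I$. Then
\[
\Big|\int_IX\cdot\dot a\,dt\Big|\lesssim N[a]\,\ell^{7/4}.
\]
\end{lem}

\begin{proof}
This is the Love-Young inequality \cite{Young}. The Riemann-Stieltjes sums over $2^k$ and $2^{k+1}$ equal subintervals differ by at most $2^k\cdot N2^{-k/4}\cdot[a](2^{-k}\ell^2)^{7/8}$, which is summable in $k$.
\end{proof}

\begin{lem}\label{phase}
Let $D=[a]+\sup r^{5/4}|\Lambda|/Y\le2$. For $t\le t_*$ and $0\le\tau\le\min\{1,t\}$,
\begin{gather}
|f(t)-e^{\tau\Delta}f(t-\tau)|\lesssim D\,Y(\sqrt\tau)\tau^{3/8},\qquad|\nab f(t)-\nab e^{\tau\Delta}f(t-\tau)|\lesssim D\,\tau^{3/8}Y/r,\label{ph1}\\
|\nab f(t)-\nab e^{t\Delta}f_0|\lesssim D\,Yr^{-1/4}.\label{ph2}
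\end{gather}
Moreover, if $|t-t'|\le1$ and $\ell=|x-x'|+|t-t'|^{1/2}$, then
\begin{equation}\label{ph3}
|f(x,t)-f(x',t')|\lesssim Y(\ell)\ell^{3/4}.
\end{equation}
\end{lem}

\begin{proof}
Fix $(x,t)$, $k\in\{0,1\}$ and $\ell\le1$, and let $I=[t-\ell^2,t-\ell^2/4]\cap[0,t]$. We claim that
\begin{equation}\label{dyadic}
\Big|\int_I\nab^ke^{(t-t')\Delta}S(t')\,dt'\Big|(x)\lesssim D\,\ell^{7/4}N,\qquad N:=\ell^{-k}\,\frac{Y(\ell+r)}{\ell+r}.
\end{equation}
For the term $\Lambda$ in \eqref{gauge} this follows from \eqref{conv}. The other term is $-\int_IX\cdot\dot a$, where
\[
X(t')=\int_\Omega\nab_x^k\cG(x,x',t-t')\,b(x';a(t'))\,dx'.
\]
Let $a,a'\in\cA$, with corresponding distance functions $r_a,r_{a'}$. Interpolating the bounds on $b$ and $\nab_ab$ gives
\[
|b(\cdot;a)-b(\cdot;a')|\lesssim|a-a'|^{1/2}\big(Y(r_a)r_a^{-3/2}+Y(r_{a'})r_{a'}^{-3/2}\big).
\]
Also $|a(t')-a(t'')|^{1/2}\le|t'-t''|^{1/4}$. By \eqref{conv} and the kernel bounds, $X$ satisfies the hypotheses of Lemma \ref{young} with constant $CN$. This proves \eqref{dyadic}. In the same way, for $k=1$ and $l\ge1$ the times with $t-t'\in[l,l+1]$ contribute $O(De^{-cl}Y_*)$.

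We now sum \eqref{dyadic} over dyadic $\ell$ in Duhamel's formula. Since $Y(s)/s$ decreases, the sum over $\ell\le\sqrt\tau$ gives \eqref{ph1}. For $k=1$ the terms decay geometrically on both sides of $\ell=r$, and this gives \eqref{ph2}.

For $t=t'$, \eqref{ph3} follows by integrating the bound on $\nab f$ in \eqref{boot}. This case implies $|e^{\tau\Delta}f-f|\lesssim Y(\sqrt\tau)\tau^{3/8}$ at each time. The general case then follows from \eqref{ph1}.
\end{proof}

Next we examine the cores, where the twist disappears in the limit. Let $\cL_0w=\Delta w+(1-\rho_0^2)w-2(U_0,w)U_0$.

\begin{lem}\label{core}
On $[0,t_*]$ we have $|\dot a|=o(\ep^{-1/4})$ and $|z|=o(\ep^{3/4})$.
\end{lem}

\begin{proof}
Fix $j$ and arbitrary times $t^\ep\in[0,t_*]$. In view of the decay of $z$ in \eqref{boot}, it suffices to prove the claims along a subsequence, at time $t^\ep$, on $B(a_j,R\ep)$ for each fixed $R$.

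Step 1. Put $x=a_j(t^\ep)+\ep y$ and $t=t^\ep+\ep^2s$ with $s\le0$, and let $s_0=-\lim t^\ep/\ep^2\in[-\infty,0]$. After multiplication by a constant of modulus one,
\[
u=e^{i\ep^{3/4}\hat f}\big(U(y-\ep^{3/4}\hat a(s))+\ep^{3/4}\hat z\big),\qquad \hat f(0,0)=0,\quad\hat a(0)=0.
\]
Here $\ep^{3/4}\hat z=e^{-iH_j}z$, and $\ep^{3/4}\hat f$ equals $f+\bar\omega+H_j$ up to a constant. The terms $\bar\omega$ and $H_j$ contribute $o(1)$ to $\hat f$ on compact sets. By \eqref{boot} and \eqref{ph3}, $\hat f$ and $\hat a$ are locally bounded and equicontinuous.

The function $W=\ep^{-3/4}(u-U(y))$ is locally bounded. Both $u$ and $U$ solve the rescaled equation, so
\[
\partial_sW-\Delta W=\ep^{-3/4}\big(\mathcal N(U+\ep^{3/4}W)-\mathcal N(U)\big),\qquad\mathcal N(v)=(1+iq)v(1-|v|^2).
\]
Parabolic regularity bounds $W$, $\nab^2W$ and $\partial_sW$ in local H\"older norms. By \eqref{wp} these bounds hold up to the initial time. We pass to the limit and keep the same names. Then $\partial_sW=\cL_0W$, and
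\begin{equation}\label{Wlim}
\begin{gathered}
W=-\hat a\cdot\nab U_0+i\hat fU_0+\hat z,\qquad|\hat a(s)|\le|s|^{7/8},\qquad|\hat f|\lesssim|y|^{3/4}+|s|^{3/8},\\
|\nab\hat f|\lesssim(1+|y|)^{-1/4},\qquad|\hat z|+|\nab\hat z|\lesssim(1+|y|)^{-9/8},\qquad\hat z(0,s)=0.
\end{gathered}
\end{equation}

Step 2. We claim that $W=\xi\cdot\nab U_0+icU_0$ for constants $\xi\in\R^2$ and $c\in\R$. If $s_0=-\infty$, this is Lemma \ref{liouville}. If $s_0$ is finite, then by \eqref{wp} the function $\hat f(\cdot,s_0)$ is constant and $\hat z(\cdot,s_0)=0$. So $W(\cdot,s_0)$ has the stated form and lies in the kernel of $\cL_0$. The claim follows from the uniqueness of solutions with polynomial growth.

Evaluating at $y=0$, where $\nab U_0$ is invertible, gives $\hat a\equiv-\xi$. Hence $\xi=0$ and $\hat a\equiv0$. Moreover $\partial_sW\to\cL_0W=0$ locally uniformly along the sequence. Differentiating $u(a_j(t),t)=0$ now gives $\dot a_j=o(\ep^{-1/4})$, locally uniformly in $s$.

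Step 3. Put $F=\hat f-c$, so that $\hat z=-iFU_0$. By \eqref{Wlim}, $F$ is bounded, and it vanishes at $s_0$ if $s_0$ is finite. By Step 2 the limit of \eqref{gauge} is $\partial_sF=\Delta F-2\rho_0^2F$. For small $\delta>0$ the function $\phi=1+\delta e^{-|y|^2}$ satisfies $-\Delta\phi+2\rho_0^2\phi\ge c'\phi$ with $c'>0$. By comparison, $\|F(s)\|_{L^\infty}\le2e^{-c'(s-s')}\|F(s')\|_{L^\infty}$ for $s'<s$. Hence $F=0$ and $\hat z=0$.
\end{proof}

Lemma \ref{core}, item 3 of Lemma \ref{ref} and \eqref{boot} give
\begin{equation}\label{g12}
|S|+\omega+|\nab f|^2\lesssim\ep^{-1/4}Y/r,\qquad|g_1|\le o(1)\,r^{-5/4},\qquad|g_2|\lesssim\ep^{3/4}Yr^{-5/4}.
\end{equation}
For the last bound we used $|z|+\ep|\nab z|\le\ep^{7/4}/r$.

\subsection{The balance of forces}

Fix $j$, a unit vector $e$, and a scale $\ell\in[\ep,\ell_0]$, where $\ell_0=\frac12\min_\cA\sigma$. Let
\[
\cL w=\Delta w+(1+iq)\ep^{-2}\big((1-|U_j|^2)w-2(U_j,w)U_j\big)
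\]
be the linearization at $U_j$. Using the adjoint solution $\psi_e$ of Lemma \ref{adjoint}, define
\[
\Psi=\zeta\Big(\frac{x-a_j}{\ell}\Big)\frac1\ep\,\psi_e\Big(\frac{x-a_j}\ep\Big),\qquad\eta=(iU_j,\Psi),\qquad\tilde\eta=(iU_j,\cL^*\Psi).
\]
These are fixed functions of $x-a_j$. Both $\eta$ and $\tilde\eta$ are odd, so they have mean zero. The function $\cL^*\Psi$ is supported in the annulus $\ell\le|x-a_j|\le2\ell$. Lemma \ref{adjoint} and $qY\lesssim1$ give
\begin{equation}\label{Psi}
|\Psi|+r|\nab\eta|+r^2|\tilde\eta|\lesssim\frac1{Yr},\qquad|(U_j,\Psi)|\lesssim\frac1{Y^2r},\qquad|\nab\Psi|+r|\cL^*\Psi|\lesssim\frac1{r^2}.
\end{equation}

We first compute the friction.

\begin{lem}\label{friction}
Let $L_\ell=\log(\ell/\ep)$. For $\xi\in\R^2$,
\[
\langle\xi\cdot\nab U_j,\Psi\rangle=\pi\,\frac{\sin(qL_\ell)}{q}\,\big(e^{-iqL_\ell}\xi\big)\cdot e+O\big(1+o(1)L_\ell\big)|\xi|.
\]
\end{lem}

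\begin{proof}
We use the notation of Lemma \ref{adjoint}. By \eqref{transl}, the integral of $(\xi\cdot\nab U,\psi_e)$ in $\theta$ at radius $s$ is
\[
\pi\re\Big[\xi\bar e\Big(\rho'\sfa+\frac{-i\rho\,\sfg}{s^2}\,\frac{1+ip}{1-ip}\Big)\Big].
\]
For $s\ge1$ we have $-i\rho\sfg=1+O(s^{-1/2})+o(1)$. By \eqref{arctan}, $(1+ip)/(1-ip)=e^{-2iq\log s}+O(q)$. Now integrate against $s\,ds$ over $[1,\ell/\ep]$. The term $\rho'\sfa$, the unit disc and the cutoff annulus contribute $O(|\xi|)$.
\end{proof}

\begin{prop}\label{balance}
Let $f_j=f+H_j$. There is a function $\Pi(t)=O(\ell^{7/4})$ such that, whenever $[t_1,t_2]\subset[0,t_*]$ and $t_2-t_1\le\ell^2$,
\begin{equation}\label{bal}
\big\langle(a_j(t_2)-a_j(t_1))\cdot\nab U_j,\Psi\big\rangle=\Pi(t_2)-\Pi(t_1)-\int_{t_1}^{t_2}\!\!\int f_j\tilde\eta\,dx\,dt+O(\ell^{5/2}+\ep^{7/4}).
\end{equation}
The constants do not depend on $\ell$.
\end{prop}

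\begin{proof}
Near $a_j$ we have $u=e^{i(\bar\omega+f_j)}(U_j+\tilde z)$ with $\tilde z=e^{-iH_j}z$. The current applied to the spiral $U_j$ is $Z=\nab f_j$, and $|Z|\lesssim Yr^{-1/4}$. Since $\cL(if_jU_j)=2iZ\cdot\nab U_j+i\Delta f_j\,U_j$, equation \eqref{cgl} reads
\begin{equation}\label{local}
\dot a_j\cdot\nab U_j=\dt\tilde z+i(\dt f_j+\omega)U_j-\cL(if_jU_j+\tilde z)+|Z|^2U_j-\tilde g_2.
\end{equation}
Here $\tilde g_2$ is $g_2$ with $(f,U_a,z)$ replaced by $(f_j,U_j,\tilde z)$. By Lemmas \ref{ref} and \ref{core}, $\tilde g_2$ obeys the bound for $g_2$ in \eqref{g12}, and $f_j$ obeys \eqref{ph3}. We pair \eqref{local} with $\Psi$ and integrate in time.

By \eqref{Psi}, the product of the last two terms with $\Psi$ is $O(r^{-3/2})$. They contribute $O(\ell^{5/2})$. The term with $\omega$ drops out because $\int\eta=0$. Next,
\[
\langle\cL(if_jU_j+\tilde z),\Psi\rangle=\int f_j\tilde\eta\,dx+O(\ep^{7/4}\ell^{-2}).
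\]
Define $\Pi=\langle\tilde z,\Psi\rangle+\int f_j\eta\,dx$. The remaining terms are
\[
\langle\dt\tilde z+i\dt f_j\,U_j,\Psi\rangle=\dot\Pi+\dot a_j\cdot\langle\tilde z,\nab\Psi\rangle+\dot a_j\cdot X,\qquad X=\int f_j\nab\eta\,dx=-\int\eta Z\,dx.
\]
By \eqref{boot}, $|\langle\tilde z,\Psi\rangle|\lesssim\ep^{7/4}$. With Lemma \ref{core} we also get $|\dot a_j||\langle\tilde z,\nab\Psi\rangle|\lesssim\ep^{1/2}\le\ell^{1/2}$.

It remains to estimate $\Pi$ and the pairing of the velocity with the averaged current $X$. In both we may replace $f_j$ by $F(y,t)=f_j(a_j(t)+y,t)-f_j(a_j(t),t)$. Let $r=\ep+|y|$ and $s=|t-t'|^{1/2}$. By \eqref{ph3},
\[
|F|\lesssim Y(r)r^{3/4},\qquad|F(y,t)-F(y,t')|\lesssim\min\{Y(r)r^{3/4},Y(s)s^{3/4}\}\le Y(r)r^{1/4}s^{1/2}.
\]
With \eqref{Psi} this gives $|\Pi|\lesssim\ell^{7/4}$, $|X|\lesssim\ell^{3/4}$ and $|X(t)-X(t')|\lesssim\ell^{1/4}s^{1/2}$. Lemma \ref{young} then yields $|\int_{t_1}^{t_2}\dot a_j\cdot X\,dt|\lesssim\ell^{5/2}$.
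\end{proof}

\begin{prop}\label{slow}
We have $[a]=o(1)$.
\end{prop}

\begin{proof}
By \eqref{ph3} and \eqref{Psi}, $|\int f_j\tilde\eta\,dx|\lesssim\ell^{-1/4}$. So the right side of \eqref{bal} is $O(\ell^{7/4})$. Since $qL_\ell\le\pi/2$, we have $\sin(qL_\ell)/q\ge2L_\ell/\pi$. The vector $e$ is arbitrary, so for $R$ large and $\ep$ small Lemma \ref{friction} gives
\[
|a(t_2)-a(t_1)|\lesssim\frac{\ell^{7/4}}{\log(\ell/\ep)}\qquad\text{if }\ell:=|t_2-t_1|^{1/2}\in[R\ep,\ell_0].
\]
By subdivision the same bound holds for $\ell\in[\ell_0,1]$. For $\ell\le R\ep$, Lemma \ref{core} gives the bound $o(1)R^{1/4}\ell^{7/4}$. Let $\ep\to0$ and then $R\to\infty$.
\end{proof}

\subsection{Control of the deviation}\label{sec-control}

In Regime 2 the term $q|\nab\chi|^2$ in the equation for the phase is not a perturbation at distances of order one. This calls for one more compactness argument.

\begin{lem}\label{macro}
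In both regimes, $qY|\nab f|\le o(1)\,Yr^{-1/4}$.
\end{lem}

\begin{proof}
By \eqref{Y2} and \eqref{boot} we need only consider Regime 2, and show that $q\nab f=o(1)$ on $\{r\ge\delta\}$ for each fixed $\delta>0$.

Step 1. We show that the oscillation of $qf(\cdot,t)$ over $\Omega$ is $o(1)$. Take arbitrary $t^\ep\in[0,t_*]$ and a point $x_0\in\Omega$. Along a subsequence, $s_0=-\lim t^\ep\in[-\infty,0]$ exists. By Proposition \ref{slow}, $a(t^\ep+s)$ converges to a constant $a\in\cA$. By \eqref{ph3}, $\exp\big(qf(x,t^\ep+s)-qf(x_0,t^\ep)\big)$ converges locally uniformly to a function $F>0$ with $|\nab\log F|\lesssim\min_j|x-a_j|^{-1/4}$. If $s_0$ is finite, then $F(\cdot,s_0)$ is constant by \eqref{wp}.

Locally in $\overline\Omega\setminus\{a_j\}$ write $u=e^{m+i\chi}$. A direct computation from \eqref{cgl} gives
\[
(\dt-\Delta)e^{q(\chi-qm)}=q(1+q^2)\big(2\nab m\cdot\nab\chi-q|\nab m|^2\big)e^{q(\chi-qm)}.
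\]
By \eqref{boot} and item 2 of Lemma \ref{ref}, $q\nab\chi$ is bounded and $\nab m\to0$. After multiplication by a constant, $e^{q(\chi-qm)}$ converges to $e^{\lambda s}h_aF$. This function therefore solves the Neumann heat equation away from the points $a_j$. Since $\Delta h_a=\lambda h_a$ there,
\[
h_a^2\,\partial_sF=\diverge(h_a^2\nab F)\quad\text{in }\Omega\setminus\{a_j\},\qquad\partial_\nu F=0.
\]
The flux of $h_a^2\nab F$ through $\partial B(a_j,\ell)$ is $O(\ell^{3/4}\log^2\ell)$, so we may integrate by parts on $\Omega$. It follows that the mean $\bar F$ of $F$ with weight $h_a^2$ is constant in time. As $\log F$ has bounded oscillation in $x$, the function $F$ is bounded. Furthermore
\[
\frac d{ds}\int h_a^2(F-\bar F)^2=-2\int h_a^2|\nab F|^2\le-c\int h_a^2(F-\bar F)^2,
\]
by the Poincar\'e-Sobolev inequality, since $\inf h_a>0$ and $h_a\in L^4$. Hence $F$ is constant, whether $s_0$ is finite or not.

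Step 2. Fix $\tau\in(0,1)$. For $t\ge\tau$, Step 1 gives $q\nab e^{\tau\Delta}f(t-\tau)=o(1)$. For $t\le\tau$ we have $q\nab e^{t\Delta}f_0=O(q)$. In both cases \eqref{ph1} gives $q|\nab f|\lesssim\tau^{3/8}/\delta+o(1)$ on $\{r\ge\delta\}$. Now let $\tau\to0$.
\end{proof}

\begin{thm}\label{improve}
If \eqref{boot} holds on $[0,t_*]$, then $|\Lambda|\le o(1)\,Yr^{-5/4}$ and \eqref{main-est} hold on $[0,t_*]$.
\end{thm}

\begin{proof}
We use Duhamel's formula for \eqref{zeq}:
\begin{equation}\label{duh}
z(x,t)=e^{-2t/\ep^2}e^{t\Delta}z_0+\int_0^te^{-2\tau/\ep^2}\int_\Omega\cG(x,x',\tau)\,g(x',t-\tau)\,dx'\,d\tau.
\end{equation}
By \eqref{wp} and \eqref{conv}, the first term and $\ep$ times its gradient are $o(1)\ep^2r^{-5/4}$. Times $\tau\ge1$ give an exponentially small contribution.

Step 1. Lemma \ref{ref} and \eqref{g12} give $|g|\lesssim Y^2r^{-5/4}$. The component of $g$ that enters $\Lambda$ is smaller. Indeed,
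\[
((i-q)U_a,g_0)=((i-q)U_a,\cE)+\nab f\cdot\nab|U_a|^2+q\nab f\cdot\big(2(iU_a,\nab U_a)+|U_a|^2\nab f\big).
\]
The last term is $O(qY|\nab f|/r)$. Lemmas \ref{ref} and \ref{macro} and \eqref{g12} therefore give
\[
|((i-q)U_a,g)|\lesssim\big((\ep/r)^{1/2}+o(1)\big)Yr^{-5/4}.
\]
We also have
\[
|U_{a(t)}(x)-U_{a(t-\tau)}(x')|\lesssim(|x-x'|+\sqrt\tau)\,Y/r,\qquad r=r(x,t).
\]
This follows from Lemma \ref{ref} when $|x-x'|+\sqrt\tau\le cr$, and from $|U_a|\le1$ otherwise. Take the scalar product of \eqref{duh} with $2\ep^{-2}(i-q)U_{a(t)}(x)$ and use \eqref{conv}. We obtain
\[
|\Lambda|\lesssim\big((\ep/r)^{1/2}+\ep Y^2/r+o(1)\big)Yr^{-5/4}.
\]
By \eqref{Y1} the factor in parentheses is small when $r/\ep$ is large. When $r/\ep$ is bounded, Lemma \ref{core} gives $\Lambda=o(\ep^{-5/4})$. Hence $|\Lambda|\le o(1)Yr^{-5/4}$.

Step 2. By Step 1 and Proposition \ref{slow}, the constant $D$ in Lemma \ref{phase} is $o(1)$. Then \eqref{ph2} is the asserted bound on $\nab f$. Inserting it in $g_0$ and using \eqref{Y1}, we get
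\[
|g|\lesssim\big(r^{1/5}+o(1)\big)Y^2r^{-5/4}\le o(1)\,\ep^{-5/4}(\ep/r)^{9/8}.
\]
The bound on $z$ and $\nab z$ now follows from \eqref{duh} and \eqref{conv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For small $\ep$ the inequalities \eqref{boot} are strict on a short initial interval, by \eqref{wp}. The corresponding suprema over $[0,t_*]$ are continuous in $t_*$. While \eqref{boot} holds, $\ep\nab z=o(1)$, so the zeros $a_j$ remain nondegenerate and can be continued. By Theorem \ref{improve} and the choice of $K$, none of the inequalities can become an equality while $a(t)\in\cA$. They therefore hold on $[0,t_\ep)$, and so does \eqref{main-est}.

Finally, $z(a_j)=0$ and \eqref{main-est} give $|z|\le o(1)|U_a|$. Thus $u$ and $U_a$ have the same zeros and degrees.
\end{proof}

\section{The limit in the original time scale}\label{sec-original}

\begin{proof}[Proof of Theorem \ref{T2}]
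Since $[a]=o(1)$, we have $t_\ep\to\infty$, and $a(t)=a^0+o(1)$ on bounded intervals. Since $D=o(1)$, \eqref{ph1} gives
\[
f(t+\tau)=e^{\tau\Delta}f(t)+o(Y_*),\qquad0\le\tau\le1.
\]
The semigroup is a contraction in $L^\infty$, so finitely many iterations give $f=e^{t\Delta}f_0+o(Y_*)$ on $[0,T]$. For the last assertion, note that $|e^{\Delta}f(t)-f(t)|$ is at most the oscillation of $f(t)$. By \eqref{main-est} this is at most $Ce^{-ct}+o(Y_*)$.
\end{proof}

\section{The limit in the accelerated time scale}\label{sec-accelerated}

\subsection{The Lorentz force}

We now fix a small $\ell$ in \eqref{bal} and identify the force. Define the normalized current felt by the $j$th spiral by
\begin{equation}\label{Fdef}
\begin{array}{ll}
F_j(a)=\cos\kappa\,\nab(\Theta_a-d_j\theta_j)(a_j)+\dfrac{\sin\kappa}{2\pi}\nab_{a_j}W^N(a)\quad&\text{in Regime 1},\\[6pt]
F_j(a)=\nab\hat h_j(a_j)&\text{in Regime 2}.
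\end{array}
\end{equation}
It is a smooth function on $\cC$. In this section $o(1)$ may depend on $\ell$, but the constants in $O(\cdot)$ do not.

\begin{lem}\label{force}
If $d_j=1$, then for $t<t_\ep$
\[
\int f_j\tilde\eta\,dx=2\pi\big(e^{-i\kappa}F_j(a(t))^\perp\big)\cdot e+O\big(|\log\ell|^{-1}+e^{-ct}\big)+o(1).
\]
\end{lem}

\begin{proof}
Place the origin at $a_j(t)$, and let $\kappa_\ell=-\arctan p(\ell/\ep)$. By \eqref{arctan}, $\kappa_\ell\to\kappa$ and $\cos\kappa_\ell\asymp1/Y(\ell)$. More precisely, $\cos\kappa_\ell$ is asymptotic to $\cos(qL)$ in Regime 1 and to $q(\mu-\log\ell)$ in Regime 2. Differentiating \eqref{outer} or \eqref{Ho}, we find that on the annulus $\ell\le|x|\le2\ell$
\[
\cos\kappa_\ell\,\nab H_j=F_j+O(|\log\ell|^{-1})+o(1).
\]
By \eqref{main-est}, $\cos\kappa_\ell\,\nab f=O(e^{-ct})+o(1)$ there. The function $\tilde\eta$ has mean zero and is $O(\ell^{-3}\cos\kappa_\ell)$. Up to the stated errors we may therefore replace $f_j$ by $Z\cdot x$, where $Z=F_j/\cos\kappa_\ell$.

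Write $\ep^{-1}\psi_e(x/\ep)=(A+iB)U_j/|U_j|$ and $\zeta_\ell=\zeta(x/\ell)$. Then
\[
\tilde\eta=|U_j|\Big(2\nab\zeta_\ell\cdot\nab B+B\Delta\zeta_\ell+\frac{2p(|x|/\ep)}{|x|}A\,\zeta_\ell'\Big),
\]
where $\zeta_\ell'$ is the radial derivative. Lemma \ref{adjoint} shows that the last term contributes $O(qY(\ell))+o(1)$. The same lemma and \eqref{ric} give, on the annulus,
\[
B=\cos\kappa_\ell\Big(\frac{(e^{i\kappa_\ell}e)\cdot x^\perp}{|x|^2}+\frac{O(qY(\ell))+o(1)}{\ell}\Big).
\]
Recall that $qY(\ell)\lesssim|\log\ell|^{-1}$ and $|U_j|=1+o(1)$. After an integration by parts we are left with $-\int B\,\big(2Z\cdot\nab\zeta_\ell+(Z\cdot x)\Delta\zeta_\ell\big)\,dx$. In polar coordinates its main term is
\[
-\pi\,(e^{i\kappa_\ell}e)\cdot F_j^\perp\int_\ell^{2\ell}(3\zeta_\ell'+s\zeta_\ell'')\,ds=2\pi\,(e^{i\kappa_\ell}e)\cdot F_j^\perp.\qedhere
\]
\end{proof}

\subsection{Dynamical law}

\begin{proof}[Proof of Theorem \ref{T3}]
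Let $s\le T$ with $Ls<t_\ep$, and suppose that $d_j=1$. Divide $[0,Ls]$ into at most $1+LT/\ell^2$ intervals of length at most $\ell^2$. Add the identities \eqref{bal} and divide by $L$. The terms $\Pi$ telescope, and the errors add up to $O(\ell^{1/2})+o(1)$. Since $qL_\ell\to\kappa$, Lemmas \ref{friction} and \ref{force} give
\[
\pi\frac{\sin\kappa}{\kappa}\Big(e^{-i\kappa}\big(a_j(Ls)-a_j^0\big)\Big)\cdot e=-2\pi\int_0^s\big(e^{-i\kappa}F_j(a(Ls'))^\perp\big)\cdot e\,ds'+O(|\log\ell|^{-1})+o(1),
\]
with $\sin\kappa/\kappa=1$ if $\kappa=0$. The friction and the force are rotated by the same angle. As $e$ and $\ell$ are arbitrary, we obtain for either sign of $d_j$
\begin{equation}\label{lorentz}
a_j(Ls)=a_j^0-\frac{2\kappa d_j}{\sin\kappa}\int_0^sF_j(a(Ls'))^\perp\,ds'+o(1).
\end{equation}
The formula for $\nab\Theta_a$ in terms of $G^D$ shows that $\nab^\perp(\Theta_a-d_j\theta_j)(a_j)=d_j\nab_{a_j}W^D/(2\pi)$. So in Regime 1 the vector field in \eqref{lorentz} is that of \eqref{law1}. In Regime 2 we have $2\kappa/\sin\kappa=\pi$, and it is that of \eqref{law2}.

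The vector field is Lipschitz on $\cA$. By Gronwall's lemma, $a(Ls)=a^*(s)+o(1)$ for all $s\le T$ with $Ls<t_\ep$. In particular $a$ cannot reach $\partial\cA$ by time $LT$ when $\ep$ is small.
\end{proof}

\appendix
\section{Analysis of a single spiral}\label{app}

In this appendix $\ep=1$ and $r=|x|$, and $o(1)$ refers to $q\to0$. We use two known properties of $\cL_0$:
\begin{enumerate}
\item[(V1)] $\langle\cL_0w,w\rangle\le0$ for all $w\in C_c^\infty(\R^2;\mathbb C)$ \cite{Mir,DFK}.
\item[(V2)] Every bounded solution of $\cL_0w=0$ on $\R^2$ is a real linear combination of $\partial_1U_0$, $\partial_2U_0$ and $iU_0$ \cite[Chapter 3]{PR}; see also \cite{DFK}.
\end{enumerate}
Recall that $R_q=e^{\pi/(2q)-M}$. On $[1,R_q]$ we have $Y_q\le r^{1/M}$ and $qY_q\lesssim1$.

The behavior of the radial profile is classical \cite{Gr,KH,Ha}. We include a proof of the uniform statement that we need.

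\begin{lem}\label{profile}
There is an absolute constant $M\ge200$ such that, for small $q>0$, the equation $\Delta U+(1+iq)U(1-|U|^2)=0$ has a smooth solution $U=\rho(r)e^{i(\theta+\varphi(r))}$ in $B(0,R_q)$ with $c\min\{r,1\}\le\rho\le1$. It converges to $U_0$ in $C^\infty_{loc}$. For $1\le r\le R_q$, with $p=r\varphi'$,
\begin{gather}
|\rho'|+|\rho''|+\Big|1-\rho^2-\frac{1+p^2}{r^2}\Big|\lesssim r^{-5/2},\label{rho}\\
p'=-\frac{q(1+p^2)}{r}+O(qr^{-3/2}),\label{ric}\\
-\arctan p=q\big(\log r+c_*+O(r^{-1/2})+o(1)\big),\qquad\sqrt{1+p^2}\asymp Y_q.\label{arctan}
\end{gather}
\end{lem}

\begin{proof}
The equation is equivalent to
\begin{equation}\label{ode}
\Delta\rho-V\rho+\rho(1-\rho^2)=0,\quad V=\frac{1+p^2}{r^2};\qquad(\rho^2p)'=-qr\rho^2(1-\rho^2).
\end{equation}
Let $\gamma=1/100$. Let $\mathcal K$ be the set of functions $p$ on $[0,\infty)$ that are constant on $[R_q,\infty)$ and satisfy $p(0)=0$ and $|p'|\le\gamma(1+r)^{\gamma-1}$. It is convex and compact in the uniform norm. The estimates of Step 1 are uniform in $p\in\mathcal K$, $q$ and $M$.

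Step 1. Given $p\in\mathcal K$, the first equation in \eqref{ode} has the subsolution $(1-4/r)_+^2$ and the supersolution $1$ on $(0,\infty)$. Let $\rho$ be a solution between them. Since $V-r^{-2}$ is bounded, $\rho e^{i\theta}$ has a removable singularity at $0$. Thus $\rho/r$ is a bounded positive radial solution in $\R^4$ of a linear equation with bounded potential. Harnack's inequality gives $\rho\asymp\min\{r,1\}$.

The derivative $\rho'$ is bounded and satisfies
\[
\Delta\rho'-(r^{-2}+V+3\rho^2-1)\rho'=V'\rho=O(r^{2\gamma-3}).
\]
The coefficient in parentheses exceeds $1$ for large $r$. Comparison and interior estimates give $|\rho'|+|\rho''|\lesssim r^{2\gamma-3}$, and \eqref{rho} follows.

Two such solutions satisfy $(r\rho_1'\rho_2-r\rho_1\rho_2')'=r\rho_1\rho_2(\rho_1^2-\rho_2^2)$. Integrating over $(0,\infty)$ shows that the maximal and minimal solutions coincide. So $\rho$ is unique, and by compactness it depends continuously on $p$ in $C^1_{loc}$.

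Step 2. Put $\tilde p=-q\rho^{-2}\int_0^rs\rho^2(1-\rho^2)\,ds$. Then $\tilde p'=O(q)$ on $[0,1]$ and $|\tilde p|\lesssim q(1+r)^{2\gamma}$. For $r\ge1$ it follows that
\[
\tilde p'=-qr(1-\rho^2)-2\tilde p\rho'/\rho=-q(1+p^2)/r+O(qr^{-3/2}).
\]
Map $p$ to the element of $\mathcal K$ whose derivative on $[0,R_q]$ is $\tilde p'$ truncated at $\pm\gamma(1+r)^{\gamma-1}$. By Schauder's theorem this map has a fixed point $p$.

Let $[0,r_*]\subset[0,R_q]$ be the largest interval on which the truncation is inactive. On $[1,r_*]$ we have \eqref{ric}, so $|\arctan p+q\log r|\le C_1q$ with an absolute constant $C_1$. Choose $M=\max\{200,2C_1\}$. Since $\pi/2-q\log r\ge Mq$, we get $\sqrt{1+p^2}\asymp Y_q$, and hence $|p'|\lesssim qr^{\gamma-1}$. For small $q$ this is strictly below the truncation level. Therefore $r_*=R_q$, and \eqref{ode} holds.

Step 3. Normalize $\varphi(0)=0$. Since $p\to0$ locally, uniqueness in Step 1 and elliptic regularity give $U\to U_0$. For fixed $r$,
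\[
-p(r)/q\to\rho_0(r)^{-2}\int_0^rs\rho_0^2(1-\rho_0^2)\,ds=\log r+c_*+O(r^{-1/2}).
\]
By \eqref{ric} the derivative of $q^{-1}\arctan p+\log r$ is $O(r^{-3/2})$. This proves \eqref{arctan}.
\end{proof}

Write $\chi=\theta+\varphi$, and let $\cL$ be the linearization at $U$. It annihilates the translation modes
\begin{equation}\label{transl}
\xi\cdot\nab U=e^{i\chi}\Big(\rho'\re(\bar\xi e^{i\theta})+\frac{i\rho}{r}\re\big(\bar\xi(p+i)e^{i\theta}\big)\Big).
\end{equation}
Its adjoint is $\cL^*\psi=\Delta\psi+(1-iq)(1-\rho^2)\psi-2((1+iq)U,\psi)U$.

\begin{lem}\label{adjoint}
For small $q$ there are complex functions $\sfa(r),\sfb(r)$ such that, for every unit vector $e$,
\[
\psi_e=e^{i\chi}\big(\re(\bar e\,\sfa\, e^{i\theta})+i\re(\bar e\,\sfb\, e^{i\theta})\big)
\]
is a smooth solution of $\cL^*\psi_e=0$ in $B(0,R_q)$, bounded in $C^1(B(0,1))$. For $1\le r\le R_q$,
\[
|\sfa|\lesssim\frac q{Y_qr}+\frac1{r^3},\qquad|\sfb|+r|\sfb'|+r|\sfa'|\lesssim\frac1{Y_qr},\qquad\sfg:=r(1-ip)\sfb=i+O(r^{-1/2})+o(1).
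\]
\end{lem}

\begin{proof}
Step 1. The functions of this form are those that contain only the Fourier modes $1$ and $e^{2i\theta}$. The operator $\cL^*$ preserves this class, and by rotation invariance the resulting system for $(\sfa,\sfb)$ is complex-linear. Put $\sfc=\sfa+q\sfb$. There is a nonzero solution with $\sfc(R_q)=0$. Indeed, either the Dirichlet problem in this class has a nontrivial kernel, or by the Fredholm alternative we may prescribe $(\sfa,\sfb)=(-q,1)$ at $R_q$.

Step 2. For $w=\xi\cdot\nab U$ the field $(\nab w,\psi_e)-(w,\nab\psi_e)$ is divergence free. Its flux through every circle vanishes, for every $\xi$. With $\sfb_0=\rho(p-i)/r$, this says that
\[
\rho''\sfa-\rho'\sfa'+\sfb_0'\sfb-\sfb_0\sfb'+\frac{2p}r(\rho'\sfb-\sfb_0\sfa)=0.
\]
By \eqref{rho} and \eqref{ric}, $\sfb_0'/\sfb_0=-(1+q(p+i))/r+O(r^{-3/2})$. Substituting $\sfa=\sfc-q\sfb$, we obtain for $r\ge1$
\begin{equation}\label{beq}
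\sfb'=\frac{-1+q(p-i)}r\,\sfb+O\Big(\frac{Y_q}{r}|\sfc|+r^{-3/2}(|\sfb|+|\sfc'|)\Big).
\end{equation}
The logarithmic derivative of $r(1-ip)$ is $(1-q(p-i))/r+O(r^{-3/2})$. The leading terms therefore cancel in the derivative of $\sfg$:
\begin{equation}\label{geq}
|\sfg'|\lesssim r^{-3/2}|\sfg|+Y_q^2(|\sfc|+|\sfc'|).
\end{equation}

Next write $\psi_e=e^{i\chi}(A+iB)$ and $E=A+qB$. The real part of $e^{-i\chi}\cL^*\psi_e=0$, plus $q$ times its imaginary part, reads
\[
\Delta E-2\rho^2E=2\nab\chi\cdot\nab(B-qA)+\big(\Delta\chi-q(1-\rho^2)\big)(B-qA)-(1-\rho^2-|\nab\chi|^2)E.
\]
With \eqref{beq} and Lemma \ref{profile} this gives
\begin{equation}\label{ceq}
|\sfc''-2\sfc|\lesssim r^{-1/2}(|\sfc|+|\sfc'|)+r^{-3}|\sfg|.
\end{equation}

Step 3. Let $N_1=\sup|\sfg|$ and $N_2=\sup r^3(|\sfc|+|\sfc'|)$, both taken over $[r_0,R_q]$. Integrate \eqref{geq}, and apply to \eqref{ceq} the exponentially decaying Dirichlet Green's function of $\partial_r^2-2$. We get
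\[
N_1\le|\sfg(r_0)|+Cr_0^{-1/2}(N_1+N_2),\qquad N_2\le C\big(r_0^3|\sfc(r_0)|+N_1+r_0^{-1/2}N_2\big).
\]
For a large fixed $r_0$ it follows that $N_1+N_2\lesssim|\sfa(r_0)|+|\sfb(r_0)|$. We may thus normalize $\sup_{B(0,r_0)}|\psi_e|=1$, and the asserted bounds hold.

Every subsequential limit of $\psi_e$ as $q\to0$ is a nonzero bounded solution of $\cL_0\psi=0$ in our class. By (V2) it is a translation mode of $U_0$. In particular $|\sfb(1)|\asymp1$, and we multiply $(\sfa,\sfb)$ by $i\rho_0(1)/\sfb(1)$. Then $(\sfa,\sfb)\to(\rho_0',i\rho_0/r)$ and $\sfg\to i\rho_0$ locally. Since $|\sfg'|\lesssim r^{-3/2}$ by \eqref{geq}, the last assertion follows.
\end{proof}

The following Liouville theorem was used in Lemma \ref{core}. Its first step is the usual argument for ancient solutions of polynomial growth; compare \cite{CM}.

\begin{lem}\label{liouville}
Let $\partial_sW=\cL_0W$ on $\R^2\times(-\infty,0]$, and suppose that \eqref{Wlim} holds. Then $W=\xi\cdot\nab U_0+icU_0$ for constants $\xi\in\R^2$ and $c\in\R$.
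\end{lem}

\begin{proof}
Let $Q_R=B(0,R)\times(-R^2,0]$, $R\ge1$. If $w$ is smooth and compactly supported in $\R^2\times(-\infty,0]$, then (V1) gives $\|\partial_sw\|_{L^2}\le\|\partial_sw-\cL_0w\|_{L^2}$. Apply this to a cutoff of $W$, and then use Caccioppoli's inequality:
\[
\|\partial_sW\|_{L^2(Q_R)}\lesssim R^{-1}\big\||W|+|\nab W|\big\|_{L^2(Q_{2R})}\lesssim R^{-1}\|W\|_{L^2(Q_{3R})}.
\]
We have $\|W\|_{L^2(Q_R)}\lesssim R^{15/4}$, so four iterations give $\partial_s^4W=0$. Since $W$ grows sublinearly in $s$, it does not depend on $s$.

For $r\ge1$ write $W(\cdot,0)=U_0(m+i\phi)$ with $m,\phi$ real. By \eqref{Wlim}, $|m|+|\nab m|\lesssim r^{-9/8}$ and $|\nab\phi|\lesssim r^{-1/4}$. The equation gives
\[
\Delta\phi=-2\nab\log\rho_0\cdot\nab\phi-2\nab\theta\cdot\nab m=O(r^{-17/8}).
\]
The field $(iU_0,\nab W)-(i\nab U_0,W)$ is divergence free on $\R^2$, and its radial component is $\rho_0^2\partial_r\phi$. Hence $\nab\phi$ has zero flux through large circles. Cut $\phi$ off near the unit disc. Its Laplacian then has integral zero and is $O((1+r)^{-17/8})$, so its Newtonian potential is bounded. The difference between $\phi$ and this potential is harmonic and sublinear, hence constant. Thus $W$ is bounded, and (V2) applies.
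\end{proof}

We finish with the eigenvalue problem of the far field.

\begin{lem}\label{eigen}
For $\mu\in\R$ and $a\in\cC$, problem \eqref{eig} has a unique solution with $\lambda>0$, $|\beta|=1$ and all $\beta_j>0$. It depends smoothly on $a$. Near $a_j$, the function $\hat h_j$ has the form $\phi_1+\phi_2|x-a_j|^2\log|x-a_j|$, with $\phi_1,\phi_2$ smooth in $(x,a)$.
\end{lem}

\begin{proof}
The left side of \eqref{eig} is given by a symmetric matrix with positive off-diagonal entries. By the Perron-Frobenius theorem its largest eigenvalue is simple, and is the only one with a positive eigenvector. The derivative of the matrix in $\lambda$ has entries $-\frac1{2\pi}\int_\Omega G^\lambda(x,a_j)G^\lambda(x,a_l)\,dx$, so it is negative definite. The diagonal entries tend to $+\infty$ as $\lambda\to0$. They tend to $-\infty$ as $\lambda\to\infty$, while the other entries stay bounded. Hence the largest eigenvalue equals $\mu$ for exactly one $\lambda$, and the implicit function theorem gives smoothness.

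The last assertion holds because $G^\lambda(x,x')$ differs from the Bessel function $K_0(\sqrt\lambda|x-x'|)$ by a smooth function of $(x,x',\lambda)\in\Omega\times\Omega\times(0,\infty)$.
\end{proof}

\end{document}
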